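\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,tikz}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\si}{\mathsf{i}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
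\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}

\begin{document}
\title{Exact recovery of geometry in latent space graphs\\ and the phase transition of matrix completion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study latent space graphs in which every edge reports the inner product of the hidden positions of its endpoints, and the dimension $d$ is proportional to the number of vertices $n$. We determine, with the sharp constant, when the positions can be recovered exactly. There are two phase transitions. Given their norms, the positions are identifiable as soon as the edges outnumber the degrees of freedom. The standard semidefinite program finds them above a second, explicit threshold, which depends on the connection function only through the edge density and the variance of the inner product along an edge. For a constant connection function, this gives the exact phase transition of positive semidefinite matrix completion from uniformly sampled entries, and shows that it coincides with the one for Gaussian measurements. The proofs combine a calculus for alternating entrywise and spectral functions of random matrices with a sprinkling argument that makes approximate certificates exact.
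\end{abstract}

\section{Introduction}
In a latent space graph \cite{HRH}, each vertex has a hidden position, and vertices with similar positions are more likely to be joined. Let $x_1,\dots,x_n\sim\mathcal N(0,I_d)$ be independent, and let $X\in\RR^{n\times d}$ have these rows. Given $X$, the pairs $i\ne j$ are joined independently with probabilities
\[
\sigma_{ij}:=\sigma\bigl(\inner{x_i}{x_j}/\sqrt d\bigr),
\]
where $\sigma$ is the \emph{connection function}. Liu and R\'acz \cite{LR} introduced the family $\cG(n,p,d,r)$, in which $\sigma$ is a distribution function with scale $r$, shifted to give edge density $p$. It runs from a random geometric graph at $r=0$ to the \ER{} graph $\cG(n,p)$ at $r=\infty$. They asked when the geometry can be detected, and this question now has sharp answers in many regimes \cite{MWX,HMS,DMSWX}.

This paper asks when the geometry can be \emph{recovered}. When $d$ is proportional to $n$, even the noiseless geometric graph has too few bits to determine the positions approximately \cite{MZ}. We therefore let the edges carry measurements, as in sensor network localization \cite{SY,JM}. At the \ER{} end of the family, this is the matrix completion problem of Cand\`es and Recht \cite{CR}. The convex relaxation of that problem has a sharp phase transition in simulations, but to our knowledge its location has not been established. We locate it, both at that end and when the sampled pairs depend on the geometry.

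\subsection{Latent space graphs with measured edges}
Throughout, $d/n\to\alpha\in(0,1)$ and $\beta:=1-\alpha$. We assume that
\begin{gather}
\sigma:\RR\to(0,1)\text{ is continuous and nondecreasing},\tag{A1}\label{A1}\\
\log\frac1{\sigma(z)(1-\sigma(z))}=o(z^2)\quad\text{as }|z|\to\infty.\tag{A2}\label{A2}
\end{gather}
Examples are the constants and the logistic functions of any location and scale. Let $\Omega$ consist of the edges together with some loops $ii$, each present independently with a fixed probability $\sigma_{ii}:=p_0\in(0,1]$. We observe $\inner{x_i}{x_j}$ for $ij\in\Omega$. For $p_0=1$, this amounts to knowing the norms and the edge lengths.

We call $X$ \emph{identifiable} if every $n\times d$ matrix with the same observations equals $XO$ for some orthogonal $O$. The standard efficient method of recovery is the semidefinite program
\begin{equation}\label{sdp}
\text{minimize }\tr Z\quad\text{subject to}\quad Z\succeq0,\quad Z_{ij}=\inner{x_i}{x_j}\ \ (ij\in\Omega).
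\end{equation}
It \emph{succeeds} if $XX^\top$ is its unique solution.

For $\zeta\sim\mathcal N(0,1)$, put
\[
p:=\E[\sigma(\zeta)],\qquad \bar z:=\frac{\E[\zeta\sigma(\zeta)]}p,\qquad v:=\frac{\E[(\zeta-\bar z)^2\sigma(\zeta)]}p.
\]
Thus $p$ is the limiting edge density, and $\bar z\ge0$ and $v$ are the mean and variance of the normalized inner product along an edge. Let $\rho$ be the semicircle law on $[-2,2]$. Define $\eta$, $t$ and $\Gamma$ by
\begin{equation}\label{Gamma}
\eta:=1-\frac{\alpha(1-v)}{(1-p)v},\qquad
t=\beta\eta\int(t-x)_+\,d\rho(x),\qquad
\Gamma:=-\beta^2\int x\,(t-x)_+\,d\rho(x).
\end{equation}
Since $pv<1$, we have $\beta\eta<1-\alpha^2$. The middle equation therefore has a unique root $t>-2$, which is continuous in the parameters. The last integral decreases from $0$ to $-1$ as $t$ goes from $-2$ to $2$ and is constant afterwards. Hence $0<\Gamma\le\beta^2$.

\subsection{Main results}
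An event holds \emph{with high probability} (whp) if its probability tends to one.

\begin{theorem}\label{main}
Assume \eqref{A1} and \eqref{A2}.
\begin{enumerate}
\item If $p+\Gamma<1$, then whp \eqref{sdp} fails. In fact, some positive definite matrix agrees with $XX^\top$ on all edges and on the whole diagonal.
\item If $p+\Gamma>1$, then whp \eqref{sdp} succeeds.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{ident}
Assume \eqref{A1} and \eqref{A2}, and let $p_0=1$.
\begin{enumerate}
\item If $p<\alpha(2-\alpha)$, then whp $X$ is not identifiable.
\item If $p>\alpha(2-\alpha)$, then whp $X$ is identifiable.
\end{enumerate}
\end{theorem}

For constant $\sigma$ we have $v=\eta=1$. Then $t$ minimizes the convex function $1+\beta t^2-\beta^2\int(t-x)_+^2\,d\rho$, and the minimum is $1-\Gamma$. Rewriting this function gives the following.

\begin{corollary}[Matrix completion]\label{mc}
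Reveal each entry of $XX^\top$ on or above the diagonal independently with probability $p$. Trace minimization succeeds whp if $p>p_*(\alpha)$ and fails whp if $p<p_*(\alpha)$, where
\[
p_*(\alpha)=\min_{t\ge0}\Bigl\{\alpha(2-\alpha)+\alpha(1-\alpha)t^2+(1-\alpha)^2\int(x-t)_+^2\,d\rho(x)\Bigr\}.
\]
\end{corollary}

The same curve is known to be the threshold when the entries are replaced by independent Gaussian linear measurements \cite{OH,DGM,ALMT}. Figure~\ref{fig} shows both transitions.

\begin{figure}[t]
\centering
\begin{tikzpicture}[xscale=7,yscale=4]
\fill[green!35] (0,0) rectangle (1,1);
\filldraw[fill=yellow!60] plot[smooth] coordinates {(0,0) (0.016,0.071) (0.074,0.251) (0.135,0.392) (0.232,0.562) (0.384,0.748) (0.623,0.917) (0.79,0.976) (1,1)} -- (1,0) -- cycle;
\filldraw[fill=red!35] plot[domain=0:1] (\x,{\x*(2-\x)}) -- (1,0) -- cycle;
\draw[->] (0,0) node[below left]{$0$} -- (1.06,0) node[right]{$\alpha$};
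\draw[->] (0,0) -- (0,1.1) node[above]{$p$};
\node[below] at (1,0) {$1$}; \node[left] at (0,1) {$1$};
\node at (0.21,0.89) {\eqref{sdp} succeeds};
\node at (0.66,0.35) {Not identifiable};
\draw[->] (-0.05,0.42) node[left]{Identifiable, \eqref{sdp} fails} -- (0.19,0.42);
\end{tikzpicture}
\caption{The two transitions for a constant connection function.}\label{fig}
\end{figure}

\begin{remark}
For fixed $\alpha$ and $p$, the number $\Gamma$ is strictly increasing in $v\in(0,1]$. A logistic function is strictly log-concave, so it has $v<1$. Edges chosen by the geometry are thus less useful to \eqref{sdp} than the same number of random edges, although the identifiability threshold is the same for both.
\end{remark}

\begin{remark}
Both theorems apply to $\cG(n,p,d,r)$ with the logistic function and any fixed $r>0$. The shift in that model depends on $d$, but it converges, and all conclusions are monotone in $\Omega$. Our assumptions exclude hard thresholds and the Gaussian distribution function. We do not treat rectangular matrix completion or the critical cases.
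\end{remark}

\begin{remark}
By coning \cite{Wh}, the proof of Theorem~\ref{ident} also shows that for fixed $p$, the largest dimension in which $\cG(n,p)$ is generically rigid is whp $(1-\sqrt{1-p}+o(1))n$. This is the dense case of a conjecture of Krivelevich, Lew and Michaeli \cite{KLM}. Peled and Peleg \cite{PP} settled the range $p=o(n^{-1/2})$.
\end{remark}

\subsection{Related work}
Bubeck, Ding, Eldan and R\'acz \cite{BDER} showed that a dense random geometric graph loses its geometry at $d\asymp n^3$, and Liu and R\'acz \cite{LR} gave bounds for smooth connection functions. Sharp detection thresholds were later found for smooth kernels \cite{MWX} and for sparse graphs \cite{HMS,DMSWX}. Work on recovery from an unweighted graph \cite{LS,MZ,MWX,FZ} identifies the critical dimension for approximate recovery up to constant or logarithmic factors. For measured edges, semidefinite programming on geometric graphs was analyzed in fixed dimension in \cite{JM}. The link between completion and rigidity was developed in \cite{SC}.

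The classical guarantees for matrix completion \cite{CR,CT,Gr} require $nd$ times a power of $\log n$ entries, so they are empty when $d\asymp n$. Exact thresholds are known for Gaussian measurements \cite{OH,DGM,ALMT} and, by universality, for measurement maps with independent entries \cite{OT}. Entry sampling lies outside this class.

Several ingredients of our proof have precedents. Bayati, Lelarge and Montanari \cite{BLM} used message passing to build certificates for $\ell_1$ minimization. Our iteration subtracts linear parts in the manner of orthogonal and vector approximate message passing \cite{MP,RSF}. Our diagrams are a version of graph matrices \cite{AMP} and of the graph monomials in \cite{Male}. That one entrywise nonlinearity creates free semicircular noise was shown in \cite{CS,SW}. Closest in method is the work of Potechin and Xu \cite{PX}, who used a form of free independence of graph matrices to construct a sharp solution of the Lov\'asz theta program of a random graph. Correcting a certificate with fresh batches of samples goes back to the golfing scheme of Gross \cite{Gr}. In our setting the batches may use only an arbitrarily small fraction of the samples, which calls for a different argument.

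\subsection{Organization}
Section~\ref{pre} collects standard tools. Section~\ref{calc} develops the calculus of entrywise and spectral functions, and Section~\ref{cert} uses it to construct approximate certificates on both sides of the threshold. Section~\ref{imp} proves part (a) of both theorems, and Section~\ref{pos} proves part (b).

\section{Notations and preliminaries}\label{pre}
We write $\norm\cdot_F$, $\norm\cdot_\op$ and $\norm\cdot_*$ for the Frobenius, operator and nuclear norms, $\circ$ for the entrywise product, and $J$ for the all-ones matrix. The standard normal distribution function is $\Phi$. Constants $C$ do not depend on $n$ and may change from line to line. The symmetric matrix $\sG$ has independent standard normal entries on and above the diagonal.

An $L$-Lipschitz function applied to the eigenvalues of a symmetric matrix is $L$-Lipschitz in $\norm\cdot_F$. The positive part is the projection onto a convex cone, so
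\begin{equation}\label{firm}
\norm{M_+-M'_+}_F^2\le\inner{M_+-M'_+}{M-M'}.
\end{equation}
Both facts also hold in the $L^2$ norm of a tracial von Neumann algebra.

Besides Gaussian concentration for Lipschitz functions, we use the following inequalities.

\begin{proposition}\label{tools}
\leavevmode
\begin{enumerate}
\item \cite{Pi} If $F$ is a Lipschitz function of a standard Gaussian vector and $k\ge2$, then $\norm{F-\E F}_{L^k}\le C\sqrt k\,\norm{|\nabla F|}_{L^k}$.
\item \cite{BvH} For symmetric $U$, we have $\E\norm{\sG\circ U}_\op\le C(\max_i\norm{U_{i\cdot}}_2+\sqrt{\log n}\max_{ij}|U_{ij}|)$.
\item If a symmetric matrix $R$ is linear in $\sG$ and $\norm R_F\le L\norm\sG_F$, then $\E\norm R_\op\le CL\sqrt n$.
\item Let $\mathsf B$ be symmetric with independent Bernoulli entries of means $\pi_{ij}>0$. For every seminorm $\mathsf N$ and symmetric $V$, we have $\E\,\mathsf N(V-\mathsf B\circ V/\pi)\le C\,\E\,\mathsf N(\sG\circ V/\pi)$, where the division is entrywise.
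\end{enumerate}
\end{proposition}
Part (c) is a union bound over a net of the sphere. Part (d) is symmetrization followed by the contraction principle.

A graph is \emph{rigid} in $\RR^d$ if the edge lengths of a generic placement of its vertices determine that placement locally, up to congruence. It is \emph{globally rigid} if they determine it among all placements.

\begin{proposition}\label{rigid}
Consider a graph on $n+1\ge d+2$ vertices.
\begin{enumerate}
\item \cite{AR} If it is rigid in $\RR^d$, it has at least $dn-\binom d2$ edges. If some placement in $\RR^d$ has only trivial infinitesimal motions, it is rigid in $\RR^d$.
\item \cite{Jo,GHT} If it is rigid in $\RR^{d+1}$, it is globally rigid in $\RR^d$.
\end{enumerate}
\end{proposition}

Let $W^1,W^2,W^3$ be independent GOE matrices, with $\E[W_{ij}W_{kl}]=\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. We take $W^2$ and $W^3$ independent of $(X,W^1)$. Since $XX^\top$ is orthogonally invariant, we may give $W^1$ the same ordered eigenbasis as $XX^\top$. The graph can be generated by the rule
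\begin{equation}\label{rule}
i\sim j\iff\Phi(W^2_{ij})<\sigma_{ij}.
\end{equation}

Call a symmetric random matrix \emph{regular} if it is a function of $(X,W^2,W^3)$ that commutes with relabelling the vertices and is Lipschitz in $\norm\cdot_F$, uniformly in $n$. Let $\tilde X$ be $X$ with its singular values truncated at $3\sqrt n$. Fix a Lipschitz function $\psi$ with values in $[0,1]$ that equals $1$ at $0$ and vanishes on $[(1-\sqrt\alpha)^2/2,\infty)$. Put
\[
S:=(\tilde X\tilde X^\top-dI)/\sqrt d,\qquad Q:=\psi(\tilde X\tilde X^\top/n),\qquad\beta_n:=1-d/n.
\]
Then $S$ and $\sqrt nQ$ are regular. By the standard bounds on extreme singular values, there is an event $\cE$ of probability $1-e^{-\Theta(n)}$ on which $\tilde X=X$ and $Q$ is the projection onto $\ker X^\top$.

Errors will be measured in a weighted norm. Let $\omega_{ij}:=1/(\sigma_{ij}(1-\sigma_{ij}))$ for $i\ne j$, let $\omega_{ii}:=1/p_0$, and put
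\[
|V|_\star:=\max_i\Bigl(\frac1n\sum_j(\omega_{ij}V_{ij})^8\Bigr)^{1/8}+n^{-1/16}\max_{ij}|\omega_{ij}V_{ij}|.
\]

\begin{lemma}\label{rows}
Let $Q':=Q-\beta_nI$. With high probability,
\begin{equation}\label{good}
\max_{ij}\omega_{ij}\le n^{o(1)},\qquad\max_i\frac1n\sum_j\omega_{ij}^{16}\le C,\qquad\max_i\sum_j(Q'_{ij})^4\le\frac Cn.
\end{equation}
If $V$ is regular, $\E V_{11}=0$ and $\limsup_n\E V_{12}^{16}\le\epsilon^{16}$, then whp $|V|_\star\le C\epsilon$, where $C$ does not depend on $V$ or on $\epsilon>0$.
\end{lemma}
\begin{proof}
Given $x_i$ with $\norm{x_i}^2\le2d$, the variables $\inner{x_i}{x_j}/\sqrt d$ for $j\ne i$ are independent centered normals of variance at most $2$. By \eqref{A2}, the $\omega_{ij}$ then have bounded moments of every order. Markov's inequality gives the first bound, and a fourth moment bound on the centered row averages gives the second.

Let $M$ be regular, with entries of bounded mean. Its entries are uniformly sub-Gaussian. For fixed $k\ge2$, the function $n^{-1/k}\norm{M_{i\cdot}}_k$ is $O(n^{-1/k})$-Lipschitz. Hence whp $\max|M_{ij}|\le\log n$ and $\max_in^{-1/k}\norm{M_{i\cdot}}_k\le\norm{M_{12}}_{L^k}+o(1)$. This applies to $\sqrt nQ'$ with $k=4$, because $\E Q_{11}=\beta_n+O(1/n)$ and $\E Q_{12}^2\le1/(n-1)$. The claim about $V$ follows from the case $k=16$ and the Cauchy--Schwarz inequality.
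\end{proof}

\section{Entrywise and spectral functions of random matrices}\label{calc}
We construct a Hilbert space that describes the limits of both kinds of functions. For random $n\times n$ matrices, write $\inner M{M'}_n:=n^{-2}\E\inner M{M'}$, with norm $\norm\cdot_n$.

\subsection{Diagrams and their products}
A \emph{diagram} $D$ is a finite multigraph with edge colors $c(e)\in\{1,2,3\}$ and with a left and a right \emph{terminal}, which may coincide. Only terminals may be isolated. If $D$ has $|D|$ vertices, define
\[
[D]_{ij}:=n^{1-|D|/2}\sum_\phi\ {:}\!\prod_{e=uu'}W^{c(e)}_{\phi(u)\phi(u')}\!{:}\,.
\]
The sum is over all maps $\phi$ from the vertices to $\{1,\dots,n\}$ that send the terminals to $i$ and $j$, and the colons denote the Wick product. The single edge $w_c$ of color $c$ has $[w_c]=W^c$. The edgeless diagrams $\si$ and $\sj$, on one and two vertices, have $[\si]=\sqrt nI$ and $[\sj]=J$. Exchanging the terminals gives $D^\top$.

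A product of two Wick products is a sum over partial matchings between their factors. Matched factors are replaced by their covariance, and the rest form a Wick product. Only complete matchings contribute to the expectation \cite[Chapter~3]{Ja}. For the GOE, matching two edges of the same color identifies their endpoints in one of two orientations, which we regard as part of the matching. The identifications divide the vertices into \emph{classes}.

Thus $\inner{[D]}{[D']}_n$ is a sum of $n^{\#\text{classes}-(|D|+|D'|)/2}$ over complete matchings, with corresponding terminals also identified. Every class meets both diagrams, so no exponent is positive, and $\norm{[D]}_n=O(1)$. For loopless diagrams, $\inner{[D]}{[D']}_n$ converges to
\[
\inner D{D'}:=\text{the number of isomorphisms $D\to D'$ that preserve colors and each terminal}.
\]

The \emph{series composition} $DD'$ glues the right terminal of $D$ to the left terminal of $D'$. The \emph{parallel composition} $D\|D'$ glues corresponding terminals. The empty compositions are $\si$ and $\sj$, respectively. We need three kinds of diagrams.
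\begin{itemize}
\item A \emph{block} is loopless and connected, has distinct terminals, and stays connected when any one vertex is deleted.
\item A \emph{chain} is a series composition of one or more blocks.
\item A \emph{prime} is a single edge or a chain of at least two blocks.
\end{itemize}
In a chain of at least two blocks, the terminals are not adjacent and the other vertices induce a connected graph. A parallel composition of at least two primes is a block.

\begin{lemma}\label{prod}
The following identities hold up to errors of $\norm\cdot_n$-norm $O(n^{-1/2})$.
\begin{enumerate}
\item For primes $D,D_1,\dots,D_k$,
\[
[D]\circ[D_1\|\cdots\|D_k]=[D\|D_1\|\cdots\|D_k]+\sum_l\inner D{D_l}\,[\,\|_{m\ne l}D_m].
\]
\item For blocks $D,D_1,\dots,D_k$, with the last term absent if $k=0$,
\[
n^{-1/2}[D][D_1\cdots D_k]=[DD_1\cdots D_k]+\inner{D^\top}{D_1}\,[D_2\cdots D_k].
\]
\end{enumerate}
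\end{lemma}
\begin{proof}
Write $D'$ for the second diagram, and glue it to $D$ in parallel or in series. Consider a partial matching between the edges of $D$ and $D'$. A class is \emph{closed} if it contains no terminal of the glued diagram and meets no unmatched edge. Summing over its label gives a factor $n$. Assign to a class of size $m$ the \emph{cost} $m-2$ if it is closed, and $m-1$ otherwise. The matching contributes $n^{-\text{total cost}/2}[D'']$, where $D''$ is the quotient with matched edges and closed classes removed. The empty matching gives the first term in each identity. We show that no other matching has negative total cost, and find those of cost zero.

(a) A closed class contains a nonterminal vertex of each diagram, so all costs are nonnegative. If all vanish, every class is a singleton or a closed pair. If $D$ is a single edge, it is then matched to a single edge $D_l$, respecting the terminals. Otherwise some nonterminal vertex of $D$ lies in a closed pair. All edges at both vertices of the pair are matched, so their nonterminal neighbors also lie in closed pairs. By connectivity, the matching is an isomorphism from $D$ onto one $D_l$. Conversely, each such isomorphism has cost zero.

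(b) Let $o$ be the glued vertex. Call a class \emph{active} if it meets a matched edge. Inactive classes have cost zero. Active classes other than $\{o\}$ have at least two vertices. So only $\{o\}$ can have negative cost, namely $-1$.

Take an endpoint in $D-o$ of a matched edge, and follow a path in $D-o$ from it to the left terminal. The first class on this path that is not closed is active, and has cost at least $1$. The total cost is therefore nonnegative.

Suppose that it is zero. Then $\{o\}$ is a closed class, the class just found is a pair $\{u,u'\}$ with $u\in D$ and $u'\in D'$, and all other active classes are closed pairs. The matching is thus an isomorphism between the subgraphs $K\subset D$ and $K'\subset D'$ formed by the matched edges. All edges at vertices of $K-u$ and $K'-u'$ are matched. Since $D-u$ is connected and contains $o$, we get $K=D$, and $u$ must be the left terminal. Now $K'$ has no cut vertex and contains the edges of $D_1$ at $o$, so $K'\subset D_1$. Since $D_1-u'$ is connected, $K'=D_1$. The class of the right terminal of $D_1$ is not closed, so that terminal is $u'$. Hence the matching is an isomorphism $D^\top\to D_1$. Conversely, each such isomorphism has cost zero and leaves $D_2\cdots D_k$.
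\end{proof}

\subsection{Passing to the limit}
Let $\cH_0$ be the span of $\si$, $\sj$ and the isomorphism classes of chains, and let $\cH$ be its completion. Extend $[\cdot]$ linearly to $\cH_0$. For a sequence of random matrices $M$, write $M\leadsto x$ if there are $x_k\in\cH_0$ with $x_k\to x$ and $\lim_k\limsup_n\norm{M-[x_k]}_n=0$. This relation is linear and preserves inner products and transposes.

Let $\cP$ and $\cB$ be the closed spans of the primes and of the blocks. Put $\cP_1:=\cP\ominus\operatorname{span}(w_2,w_3)$ and $\cB_1:=\cB\ominus\RR w_1$, so that
\[
\cH=\RR\si\oplus\RR\sj\oplus\cP_1\oplus\cB_1 .
\]
The two parts of Lemma~\ref{prod} give two descriptions of this space.

\emph{The entrywise description.} Regard the elements of $\cP$ as centered jointly Gaussian variables, with the inner product as covariance. Isomorphisms of parallel compositions permute their prime factors. Therefore sending a Wick product of primes to their parallel composition embeds the square-integrable functions of these variables isometrically in $\cH$. The constant $1$ goes to $\sj$, and every chaos of order at least two goes into $\cB_1$. The right side of Lemma~\ref{prod}(a) is multiplication by the Gaussian variable $D$.

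\emph{The spectral description.} Isomorphisms of chains act block by block. Therefore $\sj^\perp$ is the full Fock space over $\cB$, with vacuum $\si$. For $\xi=\xi^\top\in\cB$, the right side of Lemma~\ref{prod}(b) defines the sum of the creation and annihilation operators of $\xi$. Orthonormal vectors $\xi$ give free standard semicircular operators, and the vacuum state $\tau$ is a trace on the algebra they generate \cite[Lecture~7]{NS}. We identify an operator $y$ in this algebra with the vector $y\si$. For symmetric $\xi\in\cB_1$,
\begin{equation}\label{where}
\text{every operator generated by $w_1$ and $\xi$ lies in }\RR\si\oplus\RR\xi\oplus\cP_1,
\end{equation}
because all words of length at least two are primes.

By the Wigner and Marchenko--Pastur theorems and our coupling, $S$ and $\sqrt nQ$ are within $o(1)$ in $\norm\cdot_n$ of $\sqrt n\,g_1(W^1/\sqrt n)$ and $\sqrt n\,g_2(W^1/\sqrt n)$. Here $g_1$ is the bounded nondecreasing map that carries $\rho$ to the limiting spectral law of $S/\sqrt n$, and $g_2$ is the indicator of the lowest $\beta$ fraction of $\rho$. Define the operators $s:=g_1(w_1)$ and $q:=g_2(w_1)$. Then $q$ is a projection, and
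\[
\tau(q)=\beta,\qquad qs=-\sqrt\alpha\,q,\qquad\tau(s)=0,\qquad\norm s=1,\qquad s\in\cP_1 .
\]
For a symmetric matrix $\Xi$, let $\tilde\Xi$ be $\Xi$ with its eigenvalues truncated to $[-3\sqrt n,3\sqrt n]$.

\begin{proposition}\label{limit}
\leavevmode
\begin{enumerate}
\item Let $M^l\leadsto h_l\in\cP$ for $l\le k$. The entries of $M^1,\dots,M^k$ at a uniformly random position converge in law to $(h_1,\dots,h_k)$. For Lipschitz $f$, applied entrywise, $f(M^1,\dots,M^k)\leadsto f(h_1,\dots,h_k)$. This remains true if the diagonal is set to zero.
\item We have $S\leadsto s$ and $\sqrt nQ\leadsto q$. If $\Xi$ is symmetric and $\Xi\leadsto\xi\in\cB_1$ with $\norm\xi=1$, then $\tilde\Xi\leadsto\xi$ and $(u\sqrt nQ-Q\tilde\Xi Q)_+\leadsto(uq-q\xi q)_+$ for every $u\in\RR$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with a general observation. Let $L$ be self-adjoint on a closed subspace $\cH'\subset\cH$. Let $L_n$ be random self-adjoint operators on the space of matrices, with $L_n[x']\leadsto Lx'$ for all $x'$ in a core contained in $\cH_0$. We claim that for bounded continuous $f$,
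\begin{equation}\label{TK}
M\leadsto x\in\cH'\quad\text{implies}\quad f(L_n)M\leadsto f(L)x .
\end{equation}
Complexify, and fix $z\notin\RR$. If $x=(L-z)x'$ with $x'$ in the core, then $\norm{M-(L_n-z)[x']}_n\to0$. Such $x$ are dense and the resolvents are uniformly bounded, so \eqref{TK} holds for $f(\lambda)=(\lambda-z)^{-1}$. By the Stone--Weierstrass theorem, it holds for all continuous $f$ that vanish at infinity. For general $f$, take a compactly supported cutoff $\chi$. Then $(1-\chi)(L_n)M\leadsto(1-\chi)(L)x$, which can be made arbitrarily small, and the claim follows.

(a) By approximation, assume $h_l\in\cH_0$ and $M^l=[h_l]$. Let $L_n$ be entrywise multiplication by $M^l$, and let $L$ be multiplication by $h_l$. Polynomials are analytic vectors for $L$, so they form a core. Starting from $J$, Lemma~\ref{prod}(a) and \eqref{TK} give the convergence for products $f_1(h_1)\cdots f_k(h_k)$ of bounded continuous functions. Pairing with $J$ gives convergence in law. Second moments converge too, so the squared entries are uniformly integrable. We may therefore approximate a Lipschitz $f$ by sums of such products in $L^2$ of the limiting law. Uniform integrability also makes the diagonal negligible.

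(b) All the expressions are Lipschitz in $(\sqrt nQ,\Xi)$ as long as $\norm Q_\op\le1$, and the same holds for their limits with $\xi$ truncated to $[-3,3]$. So we may replace $g_1,g_2$ by continuous approximations, and $\Xi$ by $[\xi']$ for a symmetric $\xi'\in\cB_1\cap\cH_0$. Apply Lemma~\ref{prod}(b) and \eqref{TK} to left multiplication by $W^1/\sqrt n$ and by $[\xi']/\sqrt n$. We find that left multiplication by $g_l(W^1/\sqrt n)$ and by $\tilde\Xi/\sqrt n$ converges in the sense of \eqref{TK}. These operators are uniformly bounded, so polynomials in them converge, and so do continuous functions of self-adjoint polynomials. It remains to apply them to $\sqrt nI$. The truncation does not affect $\xi$, whose spectrum is $[-2,2]$.
\end{proof}

\section{Constructing approximate certificates}\label{cert}
Failure of \eqref{sdp} is witnessed by a matrix that vanishes on the edges and the diagonal and is positive on $\ker X^\top$. Success is witnessed by a positive matrix on $\ker X^\top$ that vanishes on the non-edges. We construct both, up to a small error, by the same iteration.

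\begin{proposition}\label{approx}
Assume \eqref{A1} and $p+\Gamma\ne1$, and generate the graph by \eqref{rule}. There is $c>0$ such that for every $\epsilon>0$ there are regular matrices $Y,Y',V$ and numbers $\theta_n$ and $\gamma\ge0$ with
\[
Y+\gamma J=\theta_nI+Y'+V,\qquad Y'_{ii}=0,\qquad|V|_\star\le\epsilon\ \text{ whp},
\]
and with the following properties on $\cE$, for large $n$.
\begin{enumerate}
\item If $p+\Gamma<1$, then $Y'$ vanishes on the edges, $\theta_n=o(\sqrt n)$, and $QYQ\succeq c\sqrt nQ$.
\item If $p+\Gamma>1$, then $Y'$ vanishes on the non-edges, $\gamma=0$, $\theta_n\ge0$, and $Y=QYQ\succeq c\sqrt nQ$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $A:=p/(1-p)$ and $B:=pv/(1-pv)$. The definition of $\eta$ then reads
\begin{equation}\label{AB}
1+\alpha-\eta=\alpha A/B .
\end{equation}

\emph{The spectral step.} Let $\xi\in\cB_1$ be a symmetric unit vector, and put $y^0:=(t\sqrt\beta\,q-q\xi q)_+$. Under the normalized trace $\tau/\beta$ of the compressed algebra, $q\xi q$ is semicircular with variance $\beta$ \cite[Lecture~14]{NS}. Let $\theta:=\beta^{3/2}\int(t-x)_+\,d\rho$ and $\mu:=-\sqrt\alpha\,\theta$. By \eqref{Gamma}, we have $t\sqrt\beta=\eta\theta$ and
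\[
\tau(y^0)=\theta,\qquad\inner{y^0}s=\mu,\qquad\inner{y^0}\xi=-\Gamma,\qquad\norm{y^0}^2=\Gamma+\eta\theta^2 .
\]
By \eqref{where}, $y^0=\theta\si+\mu s-\Gamma\xi+h^0$ with $h^0\in\cP_1$ orthogonal to $s$. Pythagoras' theorem and \eqref{AB} give
\begin{equation}\label{key}
\norm{h^0}^2+\mu^2A/B=\Gamma(1-\Gamma).
\end{equation}
Also $h^0\ne0$, because $(1-q)y^0q=0$ while $(1-q)\xi q\ne0$.

For a small $c_1>0$, define
\[
y(\xi):=\begin{cases}
y^0+\xi-\theta\si+\bigl(\mu(A/B-1)-c_1\bigr)s&\text{in case (a)},\\
y^0+c_1q&\text{in case (b)}.
\end{cases}
\]
In case (a), \eqref{AB} gives $qy(\xi)q=(q\xi q-t\sqrt\beta\,q)_++c_1\sqrt\alpha\,q$. In both cases,
\[
y(\xi)=\theta_*\si+\mu_*s+b\,\xi+h(\xi),\qquad h(\xi)\in\cP_1,\quad h(\xi)\perp s,
\]
where
\[
(\theta_*,\mu_*,b)=\begin{cases}
(0,\ \mu A/B-c_1,\ 1-\Gamma)&\text{in case (a)},\\
(\theta+c_1\beta,\ \mu-c_1\beta\sqrt\alpha,\ -\Gamma)&\text{in case (b)}.
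\end{cases}
\]
The norm $\nu:=\norm{h(\xi)}=\norm{h^0}+O(c_1)$ does not depend on $\xi$. For two inputs, \eqref{firm} gives
\[
\norm{y^0(\xi)-y^0(\xi')}^2\le-\inner{y^0(\xi)-y^0(\xi')}{\xi-\xi'}=\Gamma\norm{\xi-\xi'}^2 .
\]
Subtracting the component in $\cB_1$, we obtain
\begin{equation}\label{contr1}
\norm{h(\xi)-h(\xi')}^2\le\Gamma(1-\Gamma)\norm{\xi-\xi'}^2 .
\end{equation}

\emph{The entrywise step.} Now regard $s,w_2,w_3$ and $h=h(\xi)$ as independent Gaussian variables. Let $a$ be the indicator of $\{\Phi(w_2)<\sigma(s)\}$, and consider
\[
F_0:=(1-a)\Bigl(\frac h{1-p}+\frac{\mu_*(s-\bar z)}{1-pv}\Bigr)\ \text{ in case (a)},\qquad
F_0:=a\Bigl(\frac hp+\frac{\mu_*(s-\bar z)}{pv}\Bigr)\ \text{ in case (b)}.
\]
Its mean $\gamma$ is $-\mu_*\bar z/(1-pv)\ge0$ in case (a), and $0$ in case (b). We claim that for small $c_1$, the function $F=F_0$ satisfies
\begin{gather}
\E F=\gamma,\qquad\E[Fs]=\mu_*,\qquad\E[Fh]=\nu^2,\label{lin}\\
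\Var F-\mu_*^2-\nu^2<b^2,\qquad\bigl(\E[(\partial_hF)^2]-1\bigr)\Gamma(1-\Gamma)<b^2 .\label{strict}
\end{gather}
The identities are immediate. The first expression in \eqref{strict} is $A\nu^2+B\mu_*^2$ in case (a), and $\nu^2/A+\mu_*^2/B$ in case (b). By \eqref{key}, at $c_1=0$ both inequalities become
\[
A\,\Gamma(1-\Gamma)<(1-\Gamma)^2\ \text{ in case (a)},\qquad\Gamma(1-\Gamma)/A<\Gamma^2\ \text{ in case (b)}.
\]
These say exactly that $p+\Gamma<1$ and $p+\Gamma>1$, respectively. The claim follows by continuity, and we fix $c_1$.

We next replace $F_0$ by a Lipschitz function. Let $\chi_K(s,w_2)\ge0$ be Lipschitz functions increasing to the indicator of the open set $\{\Phi(w_2)>\sigma(s)\}$ in case (a), and to $a$ in case (b). Let $\ell_K$ be truncation to $[-K,K]$, and put
\[
F:=\chi_K(s,w_2)\bigl(a_1\ell_K(h)+a_2\ell_K(s)+a_3+a_4\ell_K(w_3)\bigr).
\]
The conditions \eqref{lin} form a linear system for $a_1,a_2,a_3$ that does not involve $a_4$. As $K\to\infty$, it converges to the nonsingular system solved by $F_0$. Thus \eqref{lin} and \eqref{strict} can be met with $a_4=0$ and a large fixed $K$. Now increase $a_4$ until the first inequality in \eqref{strict} is an equality. The second is unaffected.

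In the entrywise description of $\cH$, these conditions say that
\[
F(s,w_2,w_3,h(\xi))=\gamma\sj+\mu_*s+h(\xi)+b\,\Psi(\xi),
\]
where $\Psi(\xi)$ is again a symmetric unit vector in $\cB_1$. For centered jointly Gaussian $h,h'$ of equal variance, the Hermite expansion gives $\E(f(h)-f(h'))^2\le\E[f'(h)^2]\,\E(h-h')^2$. Applying this given $(s,w_2,w_3)$ and subtracting the component in $\cP_1$, we get
\[
b^2\norm{\Psi(\xi)-\Psi(\xi')}^2\le\bigl(\E[(\partial_hF)^2]-1\bigr)\norm{h(\xi)-h(\xi')}^2 .
\]
By \eqref{contr1} and \eqref{strict}, $\Psi$ is a strict contraction. Let $\xi_0:=w_3$, $\xi_{k+1}:=\Psi(\xi_k)$ and $h_k:=h(\xi_k)$. Then $\norm{h_{k+1}-h_k}\to0$.

\emph{The matrices.} Let $\mathsf Y(\Xi)$ be the formula for $y(\xi)$ with $\si,s,q,\xi,y^0$ replaced by $\sqrt nI$, $S$, $\sqrt nQ$, $\tilde\Xi$ and $(t\sqrt{\beta n}\,Q-Q\tilde\Xi Q)_+$. Starting from $\Xi_0:=W^3$, define
\begin{align*}
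H_k&:=\mathsf Y(\Xi_k)-\theta_*\sqrt nI-\mu_*S-b\,\Xi_k,\\
Y'_k&:=F(S,W^2,W^3,H_k)\quad\text{entrywise, with zero diagonal},\\
\Xi_{k+1}&:=(Y'_k-\gamma J-\mu_*S-H_k)/b .
\end{align*}
For fixed $k$ these matrices are regular. Proposition~\ref{limit} and induction give $\Xi_k\leadsto\xi_k$ and $H_k\leadsto h_k$. By the definitions,
\[
\mathsf Y(\Xi_{k+1})+\gamma J=\theta_*\sqrt nI+Y'_k+(H_{k+1}-H_k).
\]
Take $Y:=\mathsf Y(\Xi_{k+1})$, $Y':=Y'_k$ and $\theta_n:=\E Y_{11}+\gamma=(\theta_*+o(1))\sqrt n$. The remainder $V$ has $\E V_{11}=0$ and $V\leadsto h_{k+1}-h_k\in\cP$. So $V_{12}$ converges in law to a centered normal of variance $\norm{h_{k+1}-h_k}^2$. It is uniformly sub-Gaussian, so its moments converge. For large $k$, Lemma~\ref{rows} gives $|V|_\star\le\epsilon$ whp.

On $\cE$, the factor $\chi_K$ gives $Y'$ the required support. In case (b), we always have $Y\succeq c_1\sqrt nQ$, so $\theta_n\ge0$, and $Y=QYQ$ on $\cE$. In case (a), we have $QSQ=-\sqrt d\,Q$ on $\cE$, and the computation of $qy(\xi)q$ gives $QYQ\succeq(c_1\sqrt\alpha-o(1))\sqrt nQ$.
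\end{proof}

\section{Impossibility of recovering geometry}\label{imp}
\begin{proof}[Proof of Theorem~\ref{main}(a)]
Choose $\delta>0$ so small that $\sigma^+:=\sigma+\delta(1-\sigma)$ still has $p+\Gamma<1$. Apply Proposition~\ref{approx}(a) to the graph $G^+$ generated by $\sigma^+$. Mark the pairs independently with probabilities
\[
\pi_{ij}:=1-\sigma_{ij}/\sigma^+_{ij}\ge\delta/\omega_{ij},
\]
and let $\mathsf B$ be the matrix of marks. The unmarked edges of $G^+$ form a graph $G$ with connection function $\sigma$.

Let $V^+$ be the restriction of $V$ to the edges of $G^+$, and let $V^0$ be the diagonal part of $V$. The matrix
\[
\Delta:=Y'+V-V^0-V^++\mathsf B\circ V^+/\pi
\]
vanishes on the diagonal and on the edges of $G$. Moreover,
\[
\Delta-(Y+\gamma J)=-\theta_nI-V^0-(V^+-\mathsf B\circ V^+/\pi).
\]
Suppose $|V|_\star\le\epsilon$. By Proposition~\ref{tools}(b) and (d), the right side has expected operator norm at most $(C\epsilon/\delta+o(1))\sqrt n$. Since $\gamma J\succeq0$, Markov's inequality gives $Q\Delta Q\succeq(c/2)\sqrt nQ$ with probability at least $1-C\epsilon/(c\delta)-o(1)$. On this event $\Delta$ is positive definite on $\ker X^\top$, so $XX^\top+u\Delta\succ0$ for small $u>0$. This matrix is feasible and has the same trace as $XX^\top$. Since $\epsilon$ is arbitrary, the claim follows.
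\end{proof}

\begin{proof}[Proof of Theorem~\ref{ident}(a)]
Add a vertex at the origin and join it to all others. The observations are equivalent to the edge lengths of this \emph{cone graph}, and its placement is almost surely a translate of a generic one. Disjoint pairs are joined independently, so the cone graph has whp $(p+o(1))n^2/2$ edges. This is less than $dn-\binom d2=(\alpha(2-\alpha)+o(1))n^2/2$. Apply Proposition~\ref{rigid}(a).
\end{proof}

\section{Recovering geometry using the semidefinite program}\label{pos}
A certificate of success must annihilate $X$ exactly, so a small error cannot simply be absorbed by the margin $c$. The next proposition removes this obstacle. It holds all the way down to the identifiability threshold.

Assume $p>\alpha(2-\alpha)=1-\beta^2$, and fix $\delta>0$ with $(1-\delta)p>1-\beta^2$. Let $\Omega_0$ be the edge set generated by \eqref{rule} with $(1-\delta)\sigma$ in place of $\sigma$. For $k\ge1$, let $\delta_k:=2^{-k}\delta$, and let the \emph{batch} $\Omega_k$ contain each pair or loop $ij$ with probability $\delta_k\sigma_{ij}$. Given $X$, these choices are independent of each other and of everything else. Since $\sum_k\delta_k=\delta$, we may couple so that $\bigcup_{k\ge0}\Omega_k\subset\Omega$.

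\begin{proposition}\label{exact}
There is a constant $C$, depending only on $\alpha,\sigma,p_0$ and $\delta$, such that the following holds. Let $V$ be a symmetric matrix determined by $(X,W^2,W^3)$, and let $\lambda>0$. With probability at least $1-C/\lambda-o(1)$, every symmetric $\Delta$ that vanishes on $\Omega$ satisfies
\[
\norm\Delta_F\le2n^3\norm{Q\Delta Q}_*\qquad\text{and}\qquad|\inner V\Delta|\le\lambda\sqrt n\,|V|_\star\norm{Q\Delta Q}_* .
\]
\end{proposition}

We use two operations on an error matrix $M$. The first removes a part supported on $\Omega_0$. The second removes a part of the form $QMQ$:
\[
\cT M:=M-\beta_n^{-2}QMQ .
\]

\subsection{Estimating the alternating products}
Let $N:=\binom n2$, and let $\cT_0$ be the compression of $\cT$ to symmetric matrices with zero diagonal. We view it as a symmetric $N\times N$ matrix indexed by pairs $e,f,g$. On $\cE$, the map $M\mapsto QMQ$ is a projection of rank $\beta_n^2N+O(n)$. Therefore
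\begin{equation}\label{square}
\tr\cT_0=O(n),\qquad\cT_0^2=\kappa I+\kappa'\cT_0+\mathcal R,
\end{equation}
where $\kappa:=\beta_n^{-2}-1$, $\kappa':=2-\beta_n^{-2}$, and $\mathcal R$ has bounded norm and rank at most $n$.

The indicator $\chi$ of $\{\Phi(w_2)<(1-\delta)\sigma(s)\}$ satisfies $(\beta^{-2}-1)\Var\chi<(\E\chi)^2$, because $(1-\delta)p>1-\beta^2$. Fix instead a bounded Lipschitz function $\chi(s,w_2)$ that vanishes outside this set and satisfies the same inequality. Let $\mathcal D$ be the diagonal $N\times N$ matrix with entries
\[
\mathcal D_e:=1-\chi(S_e,W^2_e)/\E[\chi(S_e,W^2_e)].
\]
Then $\E\mathcal D_e=0$ and $\lim_n\kappa\,\E\mathcal D_e^2<1$. On $\cE$, the matrix $M-\mathcal DM$ is supported on $\Omega_0$.

\begin{lemma}\label{alt}
There is $\varrho\in(0,1)$ such that whp, for all $1\le m\le(\log n)^{3/4}$, every row of $(\cT_0\mathcal D)^m$ has Euclidean norm at most $\varrho^m$.
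\end{lemma}
\begin{proof}
Let $R_j:=\cT_0(\mathcal D\cT_0)^j$, so that $\norm{R_j}_\op\le C^{j+1}$. Let $r_j:=\max_{e,f}|R_j(e,f)|$, and let $\epsilon_j$ be the norm of $r_j$ in $L^{\log n}$. We first show that
\begin{equation}\label{words}
\epsilon_j\le n^{-1/2+o(1)}\qquad\text{for }0\le j\le2(\log n)^{3/4}.
\end{equation}

Differentiate in a unit direction of the underlying Gaussian variables. By regularity, $\norm{\dot\cT_0}_\op\le Cn^{-1/2}$ and $\sum_g\dot{\mathcal D}_g^2\le C$. Differentiating a factor $\mathcal D$ in $R_j(e,f)$ gives $\sum_gR_i(e,g)\dot{\mathcal D}_gR_{j-1-i}(g,f)$, which is at most $C^{j-i}r_i$ in absolute value by the Cauchy--Schwarz inequality. Thus
\begin{equation}\label{grad}
|\nabla R_j(e,f)|\le C^{j+1}n^{-1/2}+\sum_{i<j}C^{j-i}r_i .
\end{equation}

Next we bound the means. If $e\ne f$, then by vertex symmetry at least $n-2$ entries in row $e$ have the same law as $R_j(e,f)$. Hence $|\E R_j(e,f)|\le C^{j+1}n^{-1/2}$. On the diagonal, $\E R_j(e,e)=\E\tr R_j/N$, which is $O(1/n)$ for $j=0$. For $j\ge1$, cyclicity of the trace and \eqref{square} give, on $\cE$,
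\[
\tr R_j=\kappa\tr\bigl(\mathcal D(\cT_0\mathcal D)^{j-1}\bigr)+\kappa'\tr(\mathcal DR_{j-1})+O(C^jn).
\]
For $j=1$, the first trace is $\tr\mathcal D$, which has mean zero. For $j\ge2$, it is $\tr(\mathcal D^2R_{j-2})$. Hence $|\E R_j(e,e)|\le C\sum_{i<j}\epsilon_i+C^{j+1}/n$.

A maximum over $N^2$ variables costs only a constant factor in $L^{\log n}$. Proposition~\ref{tools}(a) now yields
\[
\epsilon_j\le C\sqrt{\log n}\,\Bigl(C^jn^{-1/2}+\sum_{i<j}C^{j-i}\epsilon_i\Bigr).
\]
By induction, $\epsilon_j\le(C'\sqrt{\log n})^{j+1}n^{-1/2}$, which proves \eqref{words}.

The squared row norms are the diagonal entries of $P_m:=(\cT_0\mathcal D)^m(\mathcal D\cT_0)^m$. Each factor $\mathcal D$ in this word has some $R_i$ with $i<m$ as its entire left side or its entire right side. The argument for \eqref{grad} therefore applies, and shows that $P_m(e,e)$ is within $n^{-1/2+o(1)}$ of $u_m:=\E\tr P_m/N$ in $L^{\log n}$. By \eqref{square} again,
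\[
\tr P_m=\kappa\tr(\mathcal D^2P_{m-1})+\kappa'\tr(\mathcal D^2R_{2m-2})+O(C^mn).
\]
Thus $u_0=1$ and $u_m=\kappa\,\E[\mathcal D_e^2]\,u_{m-1}+O(n^{-1/2+o(1)})$. By Markov's inequality, whp $P_m(e,e)\le(\kappa\,\E\mathcal D_e^2)^m+n^{-1/3}$ for all $e$ and all $m$ in the range. Choose $\varrho^2$ strictly between $\lim_n\kappa\,\E\mathcal D_e^2$ and $1$. Since $\varrho^{2m}\ge n^{-o(1)}$, the lemma follows.
\end{proof}

\subsection{Estimating the effect of the error}
\begin{proof}[Proof of Proposition~\ref{exact}]
Condition on $(X,W^2,W^3)$, and assume $\cE$, \eqref{good} and the conclusion of Lemma~\ref{alt}. For $k\ge1$, define the random seminorm
\[
\mathsf N_k(M):=\sup\Bigl\{\inner M\Delta:\ \Delta=\Delta^\top\text{ vanishes on }\Omega_0\cup\bigcup_{j\ge k}\Omega_j,\ \ \norm{Q\Delta Q}_*+n^{-10}\norm\Delta_F\le1\Bigr\}.
\]
It vanishes on matrices supported on $\Omega_0\cup\Omega_k$, and
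\begin{equation}\label{semi}
\mathsf N_k\le\mathsf N_{k+1},\qquad\mathsf N_k(QMQ)\le\norm M_\op,\qquad\mathsf N_k(M)\le n^{10}\norm M_F .
\end{equation}
Let $c_k$ be the supremum of $n^{-1/2}\E\,\mathsf N_k(V)$ over deterministic symmetric $V$ with $|V|_\star\le1$. By \eqref{semi}, $c_k\le n^{11}$. We claim that
\begin{equation}\label{rec}
c_k\le C\delta_k^{-C}+C\delta_k^2\,c_{k+1}\qquad\text{for }1\le k\le(\log n)^{2/3}.
\end{equation}

\emph{Using one batch.} Fix such a $V$, and let $U_{ij}:=V_{ij}/\sigma_{ij}$. Let $\mathsf B$ be the indicator matrix of $\Omega_k$. Then $\mathsf N_k(V)\le\mathsf N_{k+1}(V-\mathsf B\circ U/\delta_k)$, and $\mathsf N_{k+1}$ is independent of $\mathsf B$. By Proposition~\ref{tools}(d),
\begin{equation}\label{sym}
\E\,\mathsf N_k(V)\le C\delta_k^{-1}\,\E\,\mathsf N_{k+1}(\sG\circ U).
\end{equation}
Put $K:=\delta_k^{-3}$, and let $m$ be the least integer with $\varrho^m\le K^{-2}$. Then $m=O(k)$, so Lemma~\ref{alt} applies, and $KC^m\le\delta_k^{-C'}=n^{o(1)}$. Write $U=U'+U''$, where $U'$ retains the entries of absolute value at most $K$.

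\emph{The bounded entries.} Let $M_0$ be the off-diagonal part of $\sG\circ U'$, and let $M_j:=(\cT_0\mathcal D)^jM_0$. We have
\[
M_j=(M_j-\mathcal DM_j)+\beta_n^{-2}Q(\mathcal DM_j)Q+M_{j+1}+\text{a diagonal matrix}.
\]
Summing over $j<m$ shows that, up to a matrix supported on $\Omega_0$,
\[
\sG\circ U'=QRQ+M_m+\Lambda .
\]
Here $\Lambda$ is diagonal, and $R$, $M_m$, $\Lambda$ are linear functions of $\sG$ of norm at most $KC^m$. By Proposition~\ref{tools}(c), $\E\norm R_\op\le KC^m\sqrt n$. By Lemma~\ref{alt}, every entry of $M_m$ has standard deviation at most $K\varrho^m\le1/K$.

\emph{The large entries.} Let $M:=\sG\circ U''$, and write $M=\beta_n^{-2}QMQ+\cT M$. By Proposition~\ref{tools}(b), $\E\norm M_\op\le C\sqrt n$. Substituting $Q=\beta_nI+Q'$ gives
\[
\cT M=-\beta_n^{-1}(Q'M+MQ')-\beta_n^{-2}Q'MQ' .
\]
Since $|V|_\star\le1$, every row satisfies $\sum_l(U''_{jl})^4\le nK^{-4}$. By \eqref{good} and the Cauchy--Schwarz inequality,
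\begin{align*}
\Var(Q'M)_{ij}&=\sum_l(Q'_{il}U''_{lj})^2\le CK^{-2},\\
\Var(Q'MQ')_{ij}&\le2\sum_{l,l'}(Q'_{il}U''_{ll'}Q'_{l'j})^2\le CK^{-2}.
\end{align*}
So every entry of $\cT M$ has standard deviation at most $C/K$.

\emph{The new error.} Let $V':=M_m+\Lambda+\cT M$. It is independent of $\mathsf N_{k+1}$, so \eqref{semi} gives
\begin{equation}\label{step}
\E\,\mathsf N_{k+1}(\sG\circ U)\le\sqrt n\,\bigl(KC^m+c_{k+1}\E|V'|_\star\bigr).
\end{equation}
The matrix $V'$ is a linear function of $\sG$ of norm at most $Cn^{1/16}$. Its entries have standard deviation at most $C/K$ off the diagonal, and at most $n^{o(1)}$ on it. By \eqref{good}, the second term of $|V'|_\star$ has mean at most $n^{-1/16+o(1)}$. Each row norm in the first term has mean at most $C/K+n^{-1/8+o(1)}$, and is a Lipschitz function of $\sG$ with constant $n^{-1/8}\cdot n^{1/16+o(1)}$. Gaussian concentration gives
\[
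\E|V'|_\star\le C/K+n^{-1/16+o(1)}\le C\delta_k^3 .
\]
Together with \eqref{sym} and \eqref{step}, this proves \eqref{rec}.

\emph{Iterating.} We have $\prod_{j<k}\delta_j^2\le2^{-k(k-1)}$. With $k_*:=\lfloor(\log n)^{2/3}\rfloor$, it follows that
\[
c_1\le\sum_{k<k_*}C^k2^{-k(k-1)}\delta_k^{-C}+C^{k_*}2^{-k_*(k_*-1)}n^{11}\le C'.
\]

It remains to remove the term $n^{-10}\norm\Delta_F$. The symmetric indicator matrix $E_{ij}$ of a pair or loop has $|E_{ij}|_\star\le n^{o(1)}$. By the bound on $c_1$, whp $\sum_{i\le j}\mathsf N_1(E_{ij})\le n^3$. Every $\Delta$ vanishing on $\Omega$ then satisfies
\[
\norm\Delta_F\le n^3\bigl(\norm{Q\Delta Q}_*+n^{-10}\norm\Delta_F\bigr),
\]
which gives the first inequality of the proposition. Consequently $|\inner V\Delta|\le2\mathsf N_1(V)\norm{Q\Delta Q}_*$. Markov's inequality for $\mathsf N_1(V)$ gives the second.
\end{proof}

\subsection{Concluding the proofs}
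\begin{proof}[Proof of Theorem~\ref{main}(b)]
Choose $\delta>0$ so small that $(1-\delta)\sigma$ still has $p+\Gamma>1$. Since $\Gamma\le\beta^2$, this implies $(1-\delta)p>1-\beta^2$. Apply Proposition~\ref{approx}(b) to $\Omega_0$, and then Proposition~\ref{exact} with $\lambda=c/(2\epsilon)$.

Let $Z$ be feasible for \eqref{sdp} with $\tr Z\le\tr XX^\top$, and put $\Delta:=Z-XX^\top$. Then $\Delta$ vanishes on $\Omega$, $\tr\Delta\le0$, and $Q\Delta Q=QZQ\succeq0$. With probability at least $1-C\epsilon/c-o(1)$, every such $\Delta$ satisfies
\[
c\sqrt n\,\norm{Q\Delta Q}_*\le\inner Y\Delta=\theta_n\tr\Delta+\inner V\Delta\le\frac c2\sqrt n\,\norm{Q\Delta Q}_* .
\]
Hence $Q\Delta Q=0$, and the first inequality of Proposition~\ref{exact} gives $\Delta=0$. Neither $c$ nor $C$ depends on $\epsilon$, so the program succeeds whp.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ident}(b)]
Append an independent Gaussian column to $X$, obtaining $X^+\in\RR^{n\times(d+1)}$. Define $Q$ and $\beta_n$ from $X^+$, and keep $S$ and the graph unchanged. Lemma~\ref{rows} and the proof of Proposition~\ref{exact} used only two properties of $Q$. The matrix $\sqrt nQ$ is a Lipschitz function of the Gaussian variables that commutes with relabelling, and $Q$ is a projection of rank $\beta_nn$ outside an exponentially unlikely event. So the proposition remains valid. Taking $V=0$ and $\lambda$ large, we find that whp no nonzero symmetric $\Delta$ vanishing on $\Omega$ has $Q\Delta Q=0$.

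Let $\dot X$ be an infinitesimal motion of the cone graph placed at $X^+$, with the origin fixed. Then $\Delta:=X^+\dot X^\top+\dot X(X^+)^\top$ vanishes on $\Omega$ and has $Q\Delta Q=0$. Thus $\Delta=0$. Since $X^+$ has full column rank, $\dot X$ is an infinitesimal rotation. By Proposition~\ref{rigid}, the cone graph is rigid in $\RR^{d+1}$, and therefore globally rigid in $\RR^d$. Its placement at $X$ is almost surely a translate of a generic one, so $X$ is identifiable.
\end{proof}

\end{document}
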